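# ON THE WEDGE EXTENSION OF CR FUNCTIONS FROM LIPSCHITZ CR MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M\subset\mathbf C^{m+n}$ be a generic submanifold of CR dimension $m\ge1$ and arbitrary codimension $n\ge1$, of class $\mathcal C^1$, or only a Lipschitz graph with small constant. We prove that continuous CR functions extend holomorphically to a wedge at $p\in M$ if and only if no lower-dimensional rectifiable CR cycle of CR dimension $m$ in $M$ passes through $p$. The wedge may twist, and its aperture may decay like an arbitrarily small power of the distance to $M$. This carries the theorems of Trépreau, Tumanov and Baouendi–Rothschild over to manifolds without second derivatives. Examples of class $\mathcal C^1$ show that the cycles cannot be replaced by $\mathcal C^1$ submanifolds, nor the twisted wedges by straight ones.

---

The extension theory of CR functions rests on one local statement. If a smooth generic manifold $M$ is minimal at $p$, all CR functions extend to a wedge at $p$. This is due to Trépreau [Tr] for hypersurfaces and to Tumanov [Tu] in general. Baouendi and Rothschild [BR] proved that minimality is also necessary. The global extension theorems ([Jö], [Me]) and the work on removable singularities and CR meromorphic mappings ([MP1], [DS], [MP2]) belong to this theory.

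In codimension $n\ge2$ the theory requires more than two derivatives: the reference account [MP3] works in the class $\mathcal C^{2,\alpha}$. Yet CR functions make sense on $\mathcal C^1$ manifolds, and Harvey and Lawson [HL] define their CR meromorphic mappings in that class. For hypersurfaces this gap has been closed. Chirka and Stout [CS] remove singularities on Lipschitz graphs, and Chirka [Ch] extends Trépreau's theorem to continuous graphs. Merker and Porten [MP1] observe that, for this reason, their theorem is not the best one in codimension one.

In higher codimension we know of no extension criterion even for $\mathcal C^1$ manifolds. There is no Levi form, Sussmann's orbit theorem does not apply to $T^cM$, and boundary points of attached discs need not depend differentiably on parameters. In fact Tumanov's theorem, read literally, is false in the class $\mathcal C^1$ (Example 4.3).

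We prove a necessary and sufficient criterion for Lipschitz graphs of any codimension (Theorem 4.1). The obstructions are CR currents of the kind used by Harvey and Lawson. The proof is an induction on the codimension. Either $M$ contains a complex $m$-manifold through $p$, or its polynomial hull contains a Lipschitz manifold $Y$ of one more dimension, foliated by discs that reach $M$. Both a CR cycle in $Y$ and a wedge over $Y$ can be carried back to $M$ along these discs.

Several ingredients are classical. Solving Bishop's equation and gaining one dimension with discs go back to Bishop [Bi] and Hill–Taiani [HiT]. The Gauss kernel is that of Baouendi–Trèves [BT]. Propagation along complex curves and the deformation of disc boundaries come from Hanges–Trèves [HT] and from Tumanov. Using a CR measure on the obstruction to prove necessity is the idea of [BR].

Our result is local. We do not treat globally minimal manifolds, or indeterminacy points of CR meromorphic mappings, in the Lipschitz class. Sections 1–3 contain the tools, Section 4 the statement and the examples, and Sections 5 and 6 the two main implications.

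## 1. Lipschitz graphs and CR cycles

Write $N=m+n$ and $(w,z)\in\mathbf C^m\times\mathbf C^n$, $z=x+iy$. Put $z\cdot z'=\sum z_jz_j'$ and $Q(z)=z\cdot z$, so that $\operatorname{Re}Q(z)=|x|^2-|y|^2$.

For $0<\varepsilon\le1/10$, an *$\varepsilon$-graph* is a set
$$M=\{y=h(w,x)\},\qquad h:\mathbf C^m\times\mathbf R^n\to\mathbf R^n\quad\varepsilon\text{-Lipschitz}.$$
Its fibre over $w$ is denoted $M_w$. A function given on a closed ball is always extended by composing with the nearest point retraction. Thus a generic $\mathcal C^1$ submanifold is, near each point and in suitable affine coordinates, an $\varepsilon$-graph with $\varepsilon$ as small as we like.

Let $E$ be a real linear space of limits of secant vectors of $M$. Then $|y|\le\varepsilon|(w,x)|$ on $E$, so $E\cap\{w=0\}$ is totally real. Hence:

**(1.1)** *Vectors of $E\cap\{w=0\}$ that are independent over $\mathbf R$ are independent over $\mathbf C$. Every complex subspace of $E$ projects injectively to $\mathbf C^m$.*

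A continuous function $f$ on an open part of $M$ is *CR* if $\int_Mf\,\bar\partial\alpha=0$ for all test forms $\alpha$ of bidegree $(N,m-1)$. For integral currents we refer to [Fe].

**1.1. Definition.** A *CR cycle through* $p\in M$ is a closed, locally integral current $S$ near $p$, of dimension $2m+k$ with $0\le k<n$, such that:

1. $\operatorname{supp}S$ is a nowhere dense subset of $M$ containing $p$;
2. almost every tangent plane of $S$ contains a complex $m$-plane.

We call $M$ *minimal at* $p$ if no CR cycle passes through $p$.

Condition 2 means that the complex span of the tangent plane has dimension at most $m+k$. Equivalently, $S$ annihilates all forms of bidegree $(a,b)$ with $a>m+k$. A $\mathcal C^1$ CR submanifold of $M$, of lower dimension and of CR dimension $m$, defines a CR cycle.

By Stokes' formula, $(\tau/\pi)^{n/2}e^{-\tau Q(z-\zeta)}d\zeta$ has integral $1$ over each fibre. Since $\varepsilon$ is small, it is an approximate identity. That is, for $\psi$ continuous with compact support on $M$,
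$$(\tau/\pi)^{n/2}\int_{M_{w'}}\psi(w',\zeta)\,e^{-\tau Q(z-\zeta)}d\zeta\longrightarrow\psi(w,z)\qquad(\tau\to\infty),\tag{1.2}$$
uniformly for $(w,z)\in M$ and $|w'-w|\le1/\tau$.

Now let $0\in M$. Let $T$ be either a CR cycle near $0$, or $f[M]$ with $f$ a CR function, in which case we set $k=n$. Fix a multi-index $J$ of length $k$. Take a cutoff $\chi(x)$ equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$, with $R$ small. Take a smooth probability density $\theta_\tau\le C\tau^{2m}$ on $\mathbf C^m$, supported in $\{|w|\le1/\tau\}$. With $T$ acting in the variables $(w',\zeta)$, put
$$F_\tau(w,z)=(\tau/\pi)^{n/2}\,T\big(\theta_\tau(w-w')\,\chi(\operatorname{Re}\zeta)\,e^{-\tau Q(z-\zeta)}\,dV(w')\wedge d\zeta_J\big).$$

**1.2. Lemma.** *There are a polydisc $P$ about $0$, depending only on $R$, a constant $c>0$, and holomorphic functions $G_\tau$ on $P$ such that $F_\tau-G_\tau=O(e^{-c\tau})$ on $P$.*

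*Proof.* We have $T(\bar\partial\alpha)=0$ for $\alpha$ of bidegree $(m+k,m-1)$. For a cycle this holds because $T(d\alpha)=T(\partial\alpha)=0$.

Take for $\alpha$ the form defining $F_\tau$, with the factor $d\bar w'_j$ omitted. Then $\partial F_\tau/\partial\bar w_j$ equals a term containing $\bar\partial\chi$. On the support of that term $\operatorname{Re}Q(z-\zeta)\ge R^2/2$, provided $(w,z)$ lies in a small polydisc $3P$. So $\bar\partial_wF_\tau=O(e^{-c\tau})$ there, while $F_\tau$ is holomorphic in $z$.

Let $G_\tau$ be the Cauchy integral of $F_\tau$ in $w$ over the distinguished boundary of the $w$-factor of $2P$. The Cauchy–Green formula, applied one variable at a time, gives the estimate. ∎

For $T=f[M]$, (1.2) shows that $\pm G_\tau\to f$ on $M\cap P$. This is the Baouendi–Trèves theorem for $\varepsilon$-graphs:

**1.3. Corollary.** *Every neighbourhood $U$ of $p$ in $M$ contains a compact neighbourhood of $p$ on which all CR functions on $U$ are uniform limits of polynomials.*

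## 2. Analytic discs with Lipschitz boundary conditions

Fix an exponent $r\ge2N$ and let $r'=r/(r-1)$. Norms $\|\cdot\|_q$ refer to the normalized measure on the circle $b\Delta$. Constants denoted by $C$ depend only on $N$ and $r$, unless the context indicates otherwise. Throughout, $\varepsilon$ is small in terms of $N$ and $r$.

**2.1. Lemma.** *Let $q\in\{r',2,r\}$.*

(a) *If $U\in H^q(\Delta,\mathbf C^n)$ and $|\operatorname{Im}U|\le\varepsilon|\operatorname{Re}U|+f$ on $b\Delta$, then*
$$\|U-\operatorname{Re}U(0)\|_q\le C\big(\varepsilon|\operatorname{Re}U(0)|+\|f\|_q\big).\tag{2.1}$$

(b) *Let $\kappa_t:\mathbf R^n\to\mathbf R^n$ be $\varepsilon$-Lipschitz maps depending continuously on $t\in b\Delta$. For each $a\in\mathbf R^n$ there is exactly one $Z\in H^q$ with*
$$\operatorname{Im}Z(t)=\kappa_t(\operatorname{Re}Z(t))\quad\text{on }b\Delta,\qquad\operatorname{Re}Z(0)=a.$$

(c) *If $|\kappa_t(x)-\kappa_{t'}(x)|$ is bounded by the integral of $g\in L^r$ over the arc from $t$ to $t'$, then $\|Z'\|_r\le C\|g\|_r$.*

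*Proof.* By the theorem of M. Riesz, $\|U-\operatorname{Re}U(0)\|_q\le C\|\operatorname{Im}U\|_q$, which gives (a). The same theorem makes Bishop's equation for $\operatorname{Re}Z$ a contraction in $L^q$, which gives (b). For (c), apply (2.1) to $Z(e^{i\vartheta}\zeta)-Z(\zeta)$ and divide by $\vartheta$. ∎

In case (c), $Z$ is Hölder continuous on $\overline\Delta$ with exponent $1-1/r>1/2$. Moreover $|Z'(\zeta)|\le C\|g\|_r(1-|\zeta|)^{-1/r}$, and
$$\sup|Z|\le C\big(\|Z\|_r+\|Z\|_r^{1-1/r}\|Z'\|_r^{1/r}\big).\tag{2.2}$$
In particular, if $a$ and $\kappa$ converge uniformly while $\|g\|_r$ stays bounded, the solutions converge uniformly.

We call $\kappa_t(w,x)$ *data of slope $\varepsilon$* if it is $\varepsilon$-Lipschitz in $(w,x)$ and uniformly Lipschitz in $t$. For each fixed $w$, we write $Z_{w,a}$ for the corresponding solution.

**2.2. Lemma.** *For data of slope $\varepsilon$ and $|\zeta|<1$, the set $M^\zeta=\{(w,Z_{w,a}(\zeta))\}$ is a $2\varepsilon$-graph. The map $a\mapsto\operatorname{Re}Z_{w,a}(\zeta)$ is injective for all $|\zeta|\le1$.*

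*Proof.* Let $U=Z_{w,a}-Z_{w',a'}$ and $b=|w-w'|$. The function
$$\Phi=|\operatorname{Im}U|^2-2\varepsilon^2(|\operatorname{Re}U|^2+b^2)=(1-2\varepsilon^2)|\operatorname{Im}U|^2-2\varepsilon^2\operatorname{Re}Q(U)-2\varepsilon^2b^2$$
is subharmonic. On $b\Delta$ it is at most $-\varepsilon^2(|\operatorname{Re}U|^2+b^2)$. The Poisson kernel is at least $(1-|\zeta|)/2$, so
$$\Phi(\zeta)\le-\tfrac12\varepsilon^2(1-|\zeta|)\big(|a-a'|^2+b^2\big).$$
This gives the Lipschitz bound. For $b=0$ it also gives
$$|\operatorname{Re}U(\zeta)|^2\ge\tfrac14(1-|\zeta|)\,|a-a'|^2.$$
Hence, for $|\zeta|<1$, the map $a\mapsto\operatorname{Re}Z_{w,a}(\zeta)$ is injective and proper. It is therefore a homeomorphism of $\mathbf R^n$.

If $b=0$ and $\operatorname{Re}U(t)=0$ at a boundary point, then $U(t)=0$. By Hölder continuity $|U((1-d)t)|^2=o(d)$, and the last inequality forces $a=a'$. ∎

An injective continuous map has local degree $\pm1$. So we obtain:

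**(2.3)** *Suppose $\operatorname{Re}Z_{0,a_*}(1)=0$. Then the equation $\operatorname{Re}Z_{w,a}(\zeta)=x$ has a solution $a$ near $a_*$ whenever $(w,x,\zeta)$ is near $(0,0,1)$. This persists under uniformly small perturbations of the data with bounded Lipschitz constants in $t$.*

The next statement replaces the vanishing of the Levi form. Let $M\ni0$ be an $\varepsilon$-graph. For a polynomial $\varphi:\mathbf C\to\mathbf C^m$ with $\varphi(0)=0$, let $Z^\varphi$ be the solution for $\kappa_t=h(\varphi(t),\cdot)$ and $a=0$. Then $(\varphi,Z^\varphi)$ is a disc attached to $M$.

**2.3. Proposition.** *Suppose that $Z^\varphi(0)=0$ for all such $\varphi$ with $\|\varphi\|_{\mathcal C^1(\overline\Delta)}<\rho$. Then $M$ contains a complex $m$-dimensional manifold through $0$.*

*Proof.* Fix a degree $D$ and let $\varphi=\sum_{j=1}^Du_j\zeta^j$. By (2.1), the map $\varphi\mapsto Z^\varphi\in H^2$ is Lipschitz, hence differentiable almost everywhere. Let $L$ be its derivative at such a point. It is real linear, and $L(\psi)$ vanishes at $\zeta=0$. For almost every $t\in b\Delta$ and all variations $\psi$,
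$$|\operatorname{Im}L(\psi)(t)|\le\varepsilon\big(|\operatorname{Re}L(\psi)(t)|+|\psi(t)|\big).$$

Fix $e\in\mathbf C^m$ and write $L(\mu\zeta^je)=\mu\alpha_j+\bar\mu\beta_j$ for $\mu\in\mathbf C$. The functions $\alpha_j,\beta_j\in H^2$ vanish at $0$. For $j<D$, the variation $\psi=\mu(\zeta^{j+1}-t\zeta^j)e$ vanishes at $\zeta=t$. Its image is
$$L(\psi)(t)=\mu A(t)+\bar\mu B(t),\qquad A=\alpha_{j+1}-\zeta\alpha_j,\quad B=\beta_{j+1}-\beta_j/\zeta.$$
Therefore $\operatorname{Re}Q(\mu A+\bar\mu B)\ge\frac12|\mu A+\bar\mu B|^2$ almost everywhere on $b\Delta$. Averaging over $|\mu|=1$ gives
$$4\operatorname{Re}(A\cdot B)\ge|A|^2+|B|^2.$$
But $A\cdot B$ belongs to $H^1$ and vanishes at $0$, so its mean is zero. Hence $B=0$, that is, $\beta_j=\zeta\beta_{j+1}$. It follows that $\beta_1=\zeta^{D-1}\beta_D$ vanishes to order $D$ at $0$.

Thus the Taylor coefficients of $Z^\varphi$ of order less than $D$ satisfy the Cauchy–Riemann equations in $u_1$ almost everywhere. Being Lipschitz, they are holomorphic in $u_1$ for every value of the other $u_j$, in particular for the value $0$.

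Since $D$ is arbitrary, $u\mapsto Z^{u\zeta}(\zeta_1)$ is holomorphic on $\{|u|<\rho/2\}$ for each $|\zeta_1|<1$. By uniform Hölder continuity the same holds for $\zeta_1=1$. The graph of $u\mapsto Z^{u\zeta}(1)$ lies in $M$ and contains $0$. ∎

## 3. Wedges

**3.1. Definition.** Let $M$ be the graph of $h$, and let $V$ be a ball about the $(w,x)$-coordinates of $p\in M$. A *collar of slope $\varepsilon'$* at $p$ is a Lipschitz function $h_s(w,x)$ on $[0,1]\times V$ such that $h_0=h$ and each $h_s$ is $\varepsilon'$-Lipschitz.

A *wedge at $p$, of order $\delta$ and slope $\varepsilon'$*, is a union of open balls
$$\mathcal W=\bigcup_{(w,x)\in V,\ 0<s\le1}B\big((w,\,x+ih_s(w,x)),\ c\,s^{1+\delta}\big),\qquad c>0,$$
where $h_s$ is such a collar. Its *edge* is the part of $M$ over $V$.

The set $\mathcal W$ is open and connected. The centre of each ball is at distance $O(s)$ from the corresponding point of the edge. The usual straight wedges correspond to $\delta=0$ and to translates of $M$.

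From now on $\delta=2/(r-1)$. The following proposition carries one interior point of a hull along a disc, down to its boundary.

**3.2. Proposition.** *Let $H$ be a compact polynomially convex set, and let $M\ni0$ be the graph of $h$. Let $\kappa_t$ be data of small slope $\varepsilon'$ with $\kappa_1=h$ near $0$. Let $Z_*=Z_{0,a_*}$ satisfy $Z_*(1)=0$. Assume that:*

(a) *for some $\eta>0$ and all $t$, $(w,x+i\kappa_t(w,x))\in H$ whenever $|w|+|x-\operatorname{Re}Z_*(t)|<\eta$;*

(b) *$(0,Z_*(\zeta))$ is an interior point of $H$ for some $\zeta\in\overline\Delta$.*

*Then $H$ contains a wedge at $0$ of order $\delta$ and slope $2\varepsilon'$.*

*Proof.* By continuity we may take $\zeta\in\Delta$ in (b). After a Möbius transformation fixing $1$, we may take $\zeta=0$. Choose $\varrho<1/2$ so that the image of $\{|\zeta|\le\varrho\}$ lies in $\operatorname{Int}H$. Then (a) and this property hold, with uniform margins, for all $Z=Z_{w,a}$ with $(w,a)$ near $(0,a_*)$.

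Fix such a $Z$, a point $\zeta_1$ with $d=1-|\zeta_1|<1/2$, and a vector $v\in\mathbf C^n$. The functions
$$\psi(\zeta)=i\,\frac{\zeta_1/\zeta-\bar\zeta_1\zeta}{1-|\zeta_1|^2},\qquad R(\zeta)=\frac{(\zeta-\zeta_1)(1-\bar\zeta_1\zeta)}{\zeta}$$
are real on $b\Delta$. They satisfy $\psi(\zeta_1)=i$, $R(\zeta_1)=0$ and $R(t)=|t-\zeta_1|^2$. Put $\tilde v=\operatorname{Re}v+\psi\operatorname{Im}v$. On $b\Delta$ we have $|\tilde v(t)|\le C|v|\,|t-\zeta_1|/d$.

We seek $U$ such that $\widetilde Z=Z+\tilde v+RU$ satisfies the same boundary condition as $Z$. With $X=\operatorname{Re}Z$, the condition reads
$$\operatorname{Im}U=R^{-1}\big[\kappa_t(w,X+\tilde v+R\operatorname{Re}U)-\kappa_t(w,X)\big].$$
The right side is $\varepsilon'$-Lipschitz in $\operatorname{Re}U$. Lemma 2.1 gives a solution with $\operatorname{Re}U(0)=0$ and
$$\|U\|_{r'}\le C\|\tilde v/R\|_{r'}\le C|v|\,d^{-1-1/r}.$$

By construction $\widetilde Z(\zeta_1)=Z(\zeta_1)+v$. The difference $\widetilde Z-Z$ has at most a simple pole, at $0$. Its residue $\gamma$ and the $H^{r'}$-norm of its regular part are $O(|v|d^{-1-1/r})$. The holomorphic map $\widetilde Z-\gamma/\zeta$ solves the problem with data
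$$\kappa_t\big(w,x+\operatorname{Re}(\gamma/t)\big)-\operatorname{Im}(\gamma/t).$$
By uniqueness in $H^{r'}$ and the remark after (2.2), it is uniformly close to $Z$ if $|v|\le c\,d^{1+1/r}$ with $c$ small.

In that case $(w,\widetilde Z)$ maps both boundary circles of the annulus $\{\varrho<|\zeta|<1\}$ into $H$. By the maximum principle,
$$(w,Z(\zeta_1)+v)\in H\qquad\text{for }|v|\le c\,d^{1+1/r}.$$

Take $\zeta_1=1-d$. By (2.3), over a fixed ball about the origin and for small $d$, the graph $M^{1-d}$ consists of points $(w,Z_{w,a}(1-d))$ with $(w,a)$ near $(0,a_*)$. Since $|Z'(1-d)|\le Cd^{-1/r}$, these graphs are Lipschitz in $s=d^{1-1/r}$. They tend to $M$ as $d\to0$. After rescaling $s$, they form a collar of slope $2\varepsilon'$. Finally, $d^{1+1/r}=s^{1+\delta}$. ∎

**3.3. Lemma.** *If $G$ is holomorphic on a wedge $\mathcal W$ of small slope, continuous up to the edge and zero there, then $G\equiv0$.*

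*Proof.* Let $\beta(x)$, $0\le\beta\le1$, be a Lipschitz cutoff with small support, equal to $1$ near the centre of $V$. For $w$ near the centre and $s$ small, the contour $x\mapsto x+ih_{s\beta(x)}(w,x)$ is a graph of small slope.

Apply Cauchy's theorem to the contours $h_{s'+\vartheta s\beta}$, $0\le\vartheta\le1$, and let $s'\to0$. It shows that the integral of $Ge^{-\tau Q(z-\zeta)}d\zeta$ over our contour equals its integral over $M_w$, which is $0$. By (1.2), $G$ vanishes on an open piece of the graph of $h_s$.

At the differentiability points of this generic graph, $dG=0$. So the first derivatives of $G$ vanish on the same piece. By iteration all derivatives do, and $\mathcal W$ is connected. ∎

## 4. The extension theorem

For smooth manifolds the result to be generalized is the following.

**Theorem** (Trépreau, Tumanov, Baouendi–Rothschild). *Let $M$ be a smooth generic manifold and $p\in M$. All CR functions near $p$ extend to straight wedges at $p$ if and only if $M$ contains no lower-dimensional CR submanifold through $p$ with the same CR dimension.*

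Our main result assumes no differentiability.

**4.1. Theorem.** *For each $N$ and each $\delta>0$ there is $\varepsilon>0$ with the following property. Let $M\subset\mathbf C^N$ be an $\varepsilon$-graph of CR dimension $m\ge1$ and codimension $n\ge1$, and let $p\in M$. Let "wedge" mean a wedge of order $\delta$ and slope $\sqrt\varepsilon$. Then the following are equivalent.*

(i) *$M$ is minimal at $p$, that is, no CR cycle passes through $p$.*

(ii) *The polynomial hull of every compact neighbourhood of $p$ in $M$ contains a wedge at $p$.*

(iii) *For every neighbourhood $U$ of $p$ in $M$ there is a wedge $\mathcal W$ at $p$ to which every continuous CR function on $U$ extends holomorphically, and continuously up to the edge.*

It suffices to treat $\delta=2/(r-1)$ with $r$ large. The implication (i)⇒(ii) is proved in Section 5, and (ii)⇒(i) in Section 6.

*Proof of* (ii)⇔(iii). Assume (ii). The polynomials given by Corollary 1.3 converge uniformly on the hull of a compact neighbourhood of $p$. Their limit is the required extension.

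Assume (iii). Let $K$ be a compact neighbourhood of $p$, and take for $U$ its interior in $M$. Let $q$ be a polynomial and $|\mu|>\max_K|q|$. The function $1/(q-\mu)$ has an extension $F$ to $\mathcal W$. By Lemma 3.3, $(q-\mu)F=1$ on $\mathcal W$. So $q$ omits the value $\mu$ there, and $\mathcal W\subset\widehat K$. ∎

*Remark.* For smooth $M$, our notion of minimality is Tumanov's. A CR submanifold as in his definition is a CR cycle. If there is none, his theorem gives (ii), and hence (i).

**4.2. Corollary.** *Let $M$ be a generic $\mathcal C^1$ submanifold, minimal at $p$, and let $\delta>0$. Every continuous CR mapping from a neighbourhood $U$ of $p$ to a complex manifold extends holomorphically to a wedge of order $\delta$ at $p$. Quotients $f/g$ of continuous CR functions on $U$, with $g\not\equiv0$ near $p$, extend meromorphically to a wedge that does not depend on $f$ and $g$.*

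*Proof.* Near $p$, $M$ is an $\varepsilon$-graph with $\varepsilon$ arbitrarily small. Apply (iii) to the components of the mapping in a chart, or to $f$ and $g$. ∎

**4.3. Example.** For small $\zeta$ with $\operatorname{Im}\zeta\ge0$, put
$$F(\zeta)=\zeta\sin\log\log(i/\zeta),\qquad F(0)=0.$$
As $\zeta\to0$, $\log\log(i/\zeta)=\log\log(1/|\zeta|)+o(1)$. So $F'$ is bounded and $\operatorname{Im}F'\to0$. For $0\le c<1$, consider the germ $M_c\subset\mathbf C^4$ defined by
$$y_1=|w_1|^2+|w_2|^2,\qquad y_2=\operatorname{Im}F(x_1+i|w|^2)+c\,(|w_1|^2-|w_2|^2).$$
It is of class $\mathcal C^1$, and smooth off the line $A=\{w=0,\ x_1=0\}\cap M_c$. Replacing $z_2$ by $z_2-F(z_1)$ maps $M_c\setminus A$ into a quadric. Since $F$ is a uniform limit of polynomials on a closed half-disc, the hull of a small piece of $M_c$ lies in
$$\{\,|\operatorname{Im}(z_2-F(z_1))|\le c\,y_1\,\}.\tag{4.1}$$

*Submanifolds do not suffice.* For $c=0$ the hull has no interior, so wedge extension fails at $0$.

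Yet there is no lower-dimensional $\mathcal C^1$ CR submanifold of CR dimension $2$ through $0$. Off $A$ it would locally contain the CR orbits of its points, which are the five-dimensional level sets of $z_2-F(z_1)$. A line cannot disconnect it, so it would coincide near $0$ with $M_0\cap\{z_2=F(z_1)\}$. This set has no tangent plane at $0$, because $F(x_1)/x_1$ oscillates.

*Straight wedges do not suffice.* For $0<c<1$ the quadric is a product of two strictly pseudoconvex hypersurfaces, so it is minimal everywhere. A CR cycle in $M_c$ would then be supported in $A$, which is impossible in dimension at least $4$. Hence $M_c$ is minimal at $0$, and Theorem 4.1 applies.

A straight wedge in (4.1) would contain a segment $\{tv\}$ whose $z$-components satisfy $\operatorname{Im}v_1>0$. But
$$\operatorname{Im}\big(tv_2-F(tv_1)\big)=t\big(\operatorname{Im}v_2-\operatorname{Im}v_1\,\sin\log\log(1/t)+o(1)\big),$$
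which contradicts (4.1).

## 5. Minimality implies extension

We prove the following by induction on $n$, with $N$ fixed. It gives (i)⇒(ii), since $C_n\varepsilon\le\sqrt\varepsilon$ for small $\varepsilon$.

**5.1. Proposition.** *There are constants $\varepsilon_n,C_n$ with the following property. Let $\varepsilon\le\varepsilon_n$, and let $M$ be an $\varepsilon$-graph of codimension $n$ that is minimal at $0$. Let $H$ be a compact polynomially convex set containing a neighbourhood of $0$ in $M$. Then $H$ contains a wedge at $0$ of order $\delta$ and slope $C_n\varepsilon$.*

The induction hypothesis enters only in the last step, and only when $n\ge2$.

***Step one: A path of graphs leaving $M$.*** A complex $m$-manifold in $M$ is a CR cycle. So Proposition 2.3 provides polynomials $\varphi$, with $\varphi(0)=0$ and $\rho=\|\varphi\|_{\mathcal C^1}$ arbitrarily small, for which $Z^\varphi(0)\ne0$.

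For $0\le s\le1$, use the data $h(w+s\varphi(t),x)$. Let $h^s(w,x)$ be the imaginary part at $\zeta=0$ of the solution with $a=x$. By Lemmas 2.1 and 2.2, $h^s$ is $2\varepsilon$-Lipschitz, $h^0=h$, and
$$|h^s-h^{s'}|\le C\rho\,|s-s'|.$$
The graph of $h^s$ consists of centres of discs attached to $M$, of diameter $O(\rho)$. It therefore lies in $H$ over a ball whose radius does not depend on $\rho$. Moreover $h^1(0,0)\ne0$.

Apply a real orthogonal transformation of $z$ and a dilation of $\mathbf C^N$ to arrange that $h^1(0,0)=e_1$. The Lipschitz constant in $s$ becomes some $\Lambda\ge1$. All the graphs now lie in $H$ over a ball of radius $R$, and $R/\Lambda$ is comparable to $1/\rho$. We choose $\rho$ so small that $R$ is much larger than $\Lambda/\varepsilon$.

***Step two: Discs in the fibres.*** Identify the strip $\Pi=\{0<\operatorname{Im}\lambda<1\}$ with $\Delta$, sending $i/2$ to $0$. Norms now refer to the harmonic measure $\omega$ of $i/2$. It has density $1/(2\cosh\pi\operatorname{Re}\lambda)$ on both boundary lines.

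Put $T=(r/\pi)\log(\Lambda/\varepsilon)$, and define $s(\lambda)$ on $b\Pi$ as follows. On the lower line, $s=0$. On the upper line, $s=1$ for $|\operatorname{Re}\lambda|\le T$, $s=0$ for $|\operatorname{Re}\lambda|\ge T+1$, and $s$ is linear in between. Let $E$ be the part of the upper line where $|\operatorname{Re}\lambda|\ge T-2$. By the choice of $T$,
$$\Lambda\,\|\mathbf 1_E\|_r\le C\varepsilon.$$

For $|w|,|a|\le1$, let $Z_{w,a}$ be the solution with data $h^{s(\lambda)}$. Off $E$ we have $h^{s(\lambda)}(0,0)=(\operatorname{Im}\lambda)e_1$. On $E$ the two sides differ by at most $\Lambda$. So (2.1) gives
$$\|Z_{w,a}-a-\lambda e_1\|_r\le C\varepsilon.\tag{5.1}$$

In Lemma 2.1(c) we can take $g=C\Lambda e^{\pi T}\mathbf 1_E$, whose norm is at most $C\Lambda(\Lambda/\varepsilon)^{r-1}$. By (2.2), $\sup|Z_{w,a}|\le C\Lambda/\varepsilon$. Hence the boundary of each disc $(w,Z_{w,a})$ lies in $H$, and so does the whole disc.

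Let $a_1=a_1'$, and let $\ell$ be real with $|\ell|\le2$. Put
$$U(\lambda)=Z_{w,a}(\lambda+\ell)-Z_{w',a'}(\lambda),\qquad u=\ell e_1+a-a',\qquad b=|w-w'|.$$
Then $|\ell|\le|u|$, and on $b\Pi$
$$|\operatorname{Im}U|\le2\varepsilon\big(|\operatorname{Re}U|+b\big)+\Lambda|\ell|\,\mathbf 1_E.\tag{5.2}$$
By (5.1) and Cauchy's estimate, $\operatorname{Re}U(i/2)=u+O(\varepsilon|\ell|)$. Another use of (2.1) gives
$$\|U-u\|_r\le C\varepsilon\,(|u|+b).\tag{5.3}$$

In particular $\|\partial_\lambda Z_{w,a}-e_1\|_r\le C\varepsilon$. Together with (5.1), this implies, for $|\operatorname{Re}\lambda|\le1$ and $0\le\operatorname{Im}\lambda\le3/4$,
$$|Z_{w,a}(\lambda)-a-\lambda e_1|\le C\varepsilon,\qquad|\partial_\lambda Z_{w,a}|\le C(\operatorname{Im}\lambda)^{-1/r}.\tag{5.4}$$
None of these constants depends on $\Lambda$.

***Step three: A manifold of codimension $n-1$.*** By (5.4) and Brouwer's theorem, there is $a^0$ with $|a^0|\le C\varepsilon$ and $\operatorname{Re}Z_{0,a^0}(0)=0$. The point $(0,Z_{0,a^0}(0))$ lies on $M$, so it is the origin.

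Write $z=(z_1,z'')$ and $a=(a_1,a'')$, and freeze $a_1=a_1^0$. Put
$$\sigma=(w,a''),\qquad\Psi(\sigma,\lambda)=(w,Z_{w,a}(\lambda)),\qquad|\sigma|\le1/2.$$
Let $\sigma_0$ be the parameter of $(0,a^0)$, so that $\Psi(\sigma_0,0)=0$. Let $p_1=\Psi(\sigma_0,i/2)$.

**5.2. Lemma.** (a) *For $0\le\eta\le1/2$, the map $(\sigma,t)\mapsto\Psi(\sigma,t+i\eta)$, $|t|\le1$, is injective. Its image is a $C\varepsilon$-Lipschitz graph $y=\gamma_\eta(w,x)$ contained in $H$, over a set containing the ball of radius $1/4$. Moreover $\gamma_0=h$ and $|\partial_\eta\gamma_\eta|\le C\eta^{-1/r}$.*

(b) *Near $(\sigma_0,i/2)$ the map $\Psi$ is bi-Lipschitz. Its image $Y\subset H$ is, near $p_1$, a $C\varepsilon$-graph $y''=g(w,z_1,x'')$ of CR dimension $m+1$ and codimension $n-1$.*

*Proof.* (a) For a large constant $K$, with $K\varepsilon\le1$, consider
$$\Phi=|\operatorname{Im}U|^2-K^2\varepsilon^2\big(|\operatorname{Re}U|^2+b^2\big).$$
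It is subharmonic, as in Lemma 2.2. By (5.2), on $b\Pi$,
$$\Phi\le-(K^2-12)\,\varepsilon^2\big(|\operatorname{Re}U|^2+b^2\big)+3\Lambda^2\ell^2\,\mathbf 1_E.$$

For $|t|\le1$ and $0<\eta\le1/2$, the harmonic measure of $t+i\eta$ is at least $c\eta\,\omega$ on all of $b\Pi$. It is at most $C\eta\,\omega$ on the upper line. By (5.3),
$$\int\big(|\operatorname{Re}U|^2+b^2\big)\,d\omega\ge\tfrac12\big(|u|^2+b^2\big),$$
whereas $\Lambda^2\ell^2\omega(E)\le C\varepsilon^2|u|^2$. So for $K$ large,
$$\Phi(t+i\eta)\le-\varepsilon^2\eta\,\big(|u|^2+b^2\big).$$
This gives the Lipschitz bound, and also
$$|\operatorname{Re}U(t+i\eta)|^2+b^2\ge K^{-2}\eta\,\big(|u|^2+b^2\big).$$

Injectivity follows for $\eta>0$. For $\eta=0$ it follows by Hölder continuity, as in Lemma 2.2. The first estimate in (5.4) and Brouwer's theorem show that the ball of radius $1/4$ is covered. The second gives the bound on $\partial_\eta\gamma_\eta$.

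(b) Near $\lambda=i/2$, (5.3) holds pointwise. Thus $\Psi$ differs from $(w,\lambda+a_1^0,a'')$ by a $C\varepsilon$-Lipschitz map. ∎

***Step four: $Y$ is minimal at $p_1$.*** Let $n\ge2$, and suppose that a CR cycle $S_1\subset Y$ passes through $p_1$. Its dimension is $2(m+1)+(k-1)$ with $1\le k<n$. Its tangent planes have complex span of dimension $m+k$. We construct a CR cycle in $M$ through $0$.

*The cycle is a union of discs.* Put $\widetilde S=(\Psi^{-1})_*S_1$. At almost every point, $\widetilde S$ has a tangent plane $P$ along which $\Psi$ is differentiable, and $d\Psi(P)$ is the tangent plane of $S_1$.

Let $\mathbf C_\lambda$ be the plane of the variable $\lambda$. The derivative $\partial_\lambda\Psi$ is continuous in $(\sigma,\lambda)$, so $\Psi$ is differentiable along $P+\mathbf C_\lambda$. The image $d\Psi(P)+\mathbf C\,\partial_\lambda\Psi$ consists of limits of secant vectors of $Y$. By (1.1), its maximal complex subspace has dimension at most $m+1$. This subspace is therefore the one already contained in $d\Psi(P)$. As $\Psi$ is bi-Lipschitz, we get $\mathbf C_\lambda\subset P$.

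The current $\widetilde S$ is closed, so Cartan's formula shows that it is invariant under translations in $\lambda$. Hence, locally,
$$\widetilde S=\Sigma\times[\text{disc}].$$
Here $\Sigma$ is a locally integral cycle of dimension $2m+k-1$ in the $\sigma$-space. Its support is nowhere dense and contains $\sigma_0$.

*The rank condition holds along the whole discs.* By (5.3), the map $\sigma\mapsto\Psi(\sigma,\cdot)\in H^r$ is Lipschitz. As $H^r$ is reflexive, it is differentiable along $T_\sigma\Sigma$ for almost every $\sigma$. For an oriented orthonormal basis $(\xi_j)$ of $T_\sigma\Sigma$, put
$$V_0=\partial_\lambda\Psi,\qquad V_j=\partial_{\xi_j}\Psi,\qquad1\le j\le2m+k-1.$$
These are holomorphic in $\lambda$ and uniformly bounded in $H^r$. For $\lambda$ near $i/2$ they are tangent to $S_1$, so their complex rank is at most $m+k$. The minors are holomorphic, so this bound holds for all $\lambda\in\Pi$.

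*Passage to the boundary.* Let $B$ be a small ball about $\sigma_0$ and $I=(-1/2,1/2)$. For $\eta>0$, let $S^\eta$ be the image of $(\Sigma|_B)\times[I]$ under the Lipschitz map $(\sigma,t)\mapsto\Psi(\sigma,t+i\eta)$. By Lemma 5.2(a) and continuity, some neighbourhood $O$ of $0$ misses the image of $b(B\times I)$ for all small $\eta$. In $O$, the current $S^\eta$ is therefore an integral cycle, and
$$S^\eta(\alpha)=\int_B\int_I\big\langle\alpha(\Psi),\,V_1\wedge\dots\wedge V_{2m+k-1}\wedge V_0\big\rangle(\sigma,t+i\eta)\ dt\,d\|\Sigma\|(\sigma).\tag{5.5}$$
Here the $V_j$ are regarded as real vectors.

Since $r\ge2m+k$, Hölder's inequality bounds the masses. It also shows that $S^\eta$ converges to the current $S$ given by (5.5) with $\eta=0$. By the Federer–Fleming closure theorem, $S$ is a locally integral cycle in $O$. It is supported in $M$. By the rank bound, every $S^\eta$ annihilates the forms of bidegree $(a,b)$ with $a>m+k$, and so does $S$.

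*The support.* Choose the basis so that $\xi_1,\dots,\xi_j$ have independent $w$-components and the remaining $\xi_l$ have $w$-component zero. The $w$-components of all the $V_l$ are constant in $\lambda$.

By (5.3), at $\lambda=i/2$ the vectors $V_0,V_{j+1},\dots,V_{2m+k-1}$ are within $C\varepsilon$ of orthonormal real vectors. So one of their complex minors is not identically zero. This minor belongs to $H^1$, hence is nonzero at almost every boundary point. Thus the multivector in (5.5) is nonzero almost everywhere for $\eta=0$.

Because $\Psi$ is injective at $\eta=0$, no cancellation occurs, and
$$\operatorname{supp}S=\Psi(\operatorname{supp}\Sigma\times I)\cap O.$$
This set contains $0$. It is nowhere dense in $M$, since at $\eta=0$ the map $\Psi$ is a homeomorphism onto a neighbourhood of $0$ in $M$. So $S$ is a CR cycle through $0$, contrary to the minimality of $M$.

***Step five: Return to $M$.*** Take a smoothly bounded convex domain
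$$D\subset\{|\operatorname{Re}\lambda|<1/8,\ 0<\operatorname{Im}\lambda<1/2\}$$
whose boundary contains horizontal segments about $0$ and about $i/2$. Identify $D$ with $\Delta$ so that $\lambda=0$ corresponds to $t=1$.

On $bD$ use the data $\kappa_\lambda=\gamma_{\operatorname{Im}\lambda}$. They have slope $C\varepsilon$. Indeed, the height $\eta=\operatorname{Im}\lambda$ is smooth and nonnegative along $bD$, so $|\eta'|\le C\sqrt\eta$. With Lemma 5.2(a), this makes $\kappa$ Lipschitz along $bD$.

The $z$-component $Z_*$ of $\Psi(\sigma_0,\cdot)|_D$ solves this problem for $w=0$. It passes through $0$ at $\lambda=0$ and through $p_1$ at $\lambda=i/2$. Hypothesis (a) of Proposition 3.2 holds. If $n=1$, then $Y$ is open in $\mathbf C^N$. So hypothesis (b) holds as well, and the proof is finished in this case.

Let $n\ge2$. By Step four and the induction hypothesis, $H$ contains a wedge at $p_1$ with edge in $Y$. Let $g_s$ be its collar, which has slope $C\varepsilon$. Near $p_1$ the graph of $\gamma_{1/2}=(\gamma^1,\gamma'')$ lies in $Y$, that is,
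$$\gamma''(w,x)=g\big(w,\,x_1+i\gamma^1(w,x),\,x''\big).$$

Let $\beta$, $0\le\beta\le1$, be a Lipschitz bump on $bD$, supported in a very short segment about $i/2$, with $\beta(i/2)=1$. For small $\vartheta>0$ put
$$\kappa^\vartheta_\lambda(w,x)=\kappa_\lambda(w,x)+\Big(0,\ \big(g_{\vartheta\beta(\lambda)}-g\big)\big(w,\,x_1+i\gamma^1(w,x),\,x''\big)\Big).$$
These data have slope $C\varepsilon$. They are uniformly Lipschitz in $\lambda$, and they tend to $\kappa$ as $\vartheta\to0$. Near the boundary values of $Z_*$ their graphs lie in $H$: where $\beta>0$, they lie on the graphs of the collar $g_s$.

By (2.3), there is a solution $Z^\vartheta_*$ close to $Z_*$ which passes through $0$ at $\lambda=0$. Its point at $\lambda=i/2$ lies on the graph of $g_\vartheta$, hence in the interior of $H$. Proposition 3.2 now gives a wedge at $0$ of slope $C_n\varepsilon$ contained in $H$. This proves Proposition 5.1. ∎

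## 6. A CR cycle prevents extension

Assume (ii) at $p=0$, and suppose that a CR cycle $S$ passes through $0$. Fix $J$, and let $F_\tau$, $G_\tau$ and $P$ be given by Lemma 1.2 for $T=S$. Put
$$u_\tau=\tau^{-1}\log|G_\tau|.$$

Let $D=|y-h(w,x)|$. For $(w',\zeta)\in M$ with $|w'-w|\le1/\tau$, we have
$$\operatorname{Re}Q(z-\zeta)\ge\tfrac12|x-\operatorname{Re}\zeta|^2-3D^2-O(\tau^{-2}).$$
Two consequences follow.

- Uniformly on $P$, $u_\tau\le3D^2+o(1)$.
- Each point of $(M\cap P)\setminus\operatorname{supp}S$ has a neighbourhood in $\mathbf C^N$ on which $u_\tau\le-c<0$ for large $\tau$.

Take a small compact neighbourhood $K$ of $0$ in $M$ with $H=\widehat K\subset P$. Since $G_\tau$ is a limit of polynomials on $H$, the first point gives $u_\tau\le o(1)$ on $H$.

Let $\mathcal W\subset H$ be a wedge, with collar $h_s$. The upper regularization of $\limsup u_\tau$ is plurisubharmonic, or identically $-\infty$, and it is nonpositive on $\mathcal W$. Since $\operatorname{supp}S$ is nowhere dense in $M$, the second point shows that it is negative somewhere in $\mathcal W$. It is then negative throughout $\mathcal W$. By Hartogs' lemma, on each compact subset of $\mathcal W$ we have $u_\tau\le-c<0$ for large $\tau$.

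*A linear rate near the edge.* Use the data $\kappa_t=h_{\vartheta\beta(t)}$, where $\vartheta>0$ is small and $\beta:b\Delta\to[0,1]$ is Lipschitz with $\beta(1)=0$ and $\beta(-1)=1$. By (2.3), there is a small solution $Z_{0,a_*}$ that vanishes at $1$. Its point at $-1$ belongs to $\mathcal W$.

All nearby discs $(w,Z_{w,a})$ have their boundaries in $H$, hence lie in $H$. They map one fixed subdisc of $\Delta$ into a compact subset of $\mathcal W$. By the two-constants theorem,
$$u_\tau\le-c\,d+o(1)\quad\text{on }M^{1-d},\tag{6.1}$$
for small $d$, over a fixed neighbourhood of the origin. Let $\hat h$ be the function whose graph is $M^{1-d}$. It has slope $2\sqrt\varepsilon$, and $|\hat h-h|\le Cd^{1-1/r}$ near the origin.

*Crossing the edge.* Let $(w,z)\in M$ be near $0$. Take a Lipschitz function $\beta_1\ge0$ of mean $1$ that vanishes on half of $b\Delta$. For $v\in\mathbf R^n$, solve the problem with data $\hat h(w,\cdot)+\beta_1(t)v$ and $a=x$. By Lemma 2.1, the solution $Z$ stays within $C|v|$ of the constant $x+i\hat h(w,x)$, and
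$$\operatorname{Im}Z(0)=\hat h(w,x)+v+O\big(\sqrt\varepsilon\,|v|\big).$$
By Brouwer's theorem we can choose $v$, with $|v|\le Cd^{1-1/r}$, so that $Z(0)=z$.

Half of the boundary of this disc lies on $M^{1-d}$, where (6.1) holds. On the other half, $D\le Cd^{1-1/r}$. The sub-mean value inequality gives
$$u_\tau(w,z)\le-\tfrac12c\,d+C\,d^{2-2/r}+o(1).$$
Since $r>2$, we can fix $d$ so small that the sum of the first two terms is negative. Hence $G_\tau$ and $F_\tau$ tend uniformly to zero on a neighbourhood of $0$ in $M$.

*Conclusion.* Let $\psi$ be a test function supported near $0$. Multiply $F_\tau$ by $\psi\,dV(w)\wedge dz$ and integrate over $M$. Fubini's theorem and (1.2) give, in the limit,
$$S\big(\psi\,dV(w)\wedge d\zeta_J\big)=0.$$
This holds for every $J$ of length $k$. So all the forms $dV(w)\wedge d\zeta_J$ vanish on almost every tangent plane of $S$ near $0$.

By (1.1), the complex $m$-plane contained in such a tangent plane projects isomorphically onto $\mathbf C^m$. The kernel of the projection on the tangent plane is a real $k$-plane with a complex independent basis. So one of these forms is nonzero on the tangent plane. It follows that $S=0$ near $0$, which contradicts $0\in\operatorname{supp}S$. This proves (ii)⇒(i), and with it Theorem 4.1. ∎
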